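# The return times theorem and the bilinear Hilbert transform for all p, q > 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Bourgain's return times and double recurrence theorems hold on $L^p\times L^q$ for all $p,q>1$, and even on $L\log^{20}L\times L\log^{20}L$. We also prove that the bilinear Hilbert transform and the bilinear maximal function map $L^p\times L^q$ to $L^r$ throughout the range $1/2<r<\infty$. These results were previously known for $1/p+1/q<3/2$.

## 1. Introduction

The Wiener–Wintner theorem and its uniform versions, including the operator version of Barthmann and Farhangi [BF], test the orbit of an integrable function against bounded weights. Bourgain's return times theorem [B1] allows as weights the orbits of an arbitrary second system. His double recurrence theorem [B2] takes both orbits in the same system.

Hölder's inequality extends these theorems from bounded functions to $L^p\times L^q$ when $1/p+1/q\le1$. Going further leads to the operators
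$$B_\beta(f,g)(w)=\mathrm{p.v.}\!\int f(w-t)g(w-\beta t)\frac{dt}t,\qquad M_\beta(f,g)(w)=\sup_{\rho>0}\frac1\rho\int_{|t|\le\rho}|f(w-t)g(w-\beta t)|\,dt .$$

Let $p,q>1$ and $1/r=1/p+1/q$. The best previous results are as follows.

- Lacey and Thiele [LT] bounded $B_\beta$, and Lacey [L] bounded $M_\beta$, from $L^p\times L^q$ to $L^r$ for $2/3<r<\infty$. Double recurrence follows in that range.
- Demeter, Lacey, Tao and Thiele [DLTT] proved the return times theorem for $q\ge2$. Demeter [D] extended it to $1/p+1/q<3/2$.
- In 2026 Di Plinio and Hu independently obtained weak-type bounds for the bilinear Hilbert transform at $r=2/3$; see [H]. Strong bounds for $1/2<r\le2/3$ are stated as open in [H] and [AG].
- Both ergodic theorems fail on $L^1\times L^1$ [ABM, AB], and $B_\beta$ is not of restricted weak type $(1,1,1/2)$ [AG].

We close the gap. A *system* is an invertible measure-preserving transformation of a Lebesgue probability space.

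**Theorem A.** Let $(X,\mu,T)$ be a system and let $f\in L\log^{20}L(X)$.

1. There is a set $X_f$ of full measure such that, for every $x\in X_f$, every system $(Y,\nu,S)$ and every $g\in L\log^{20}L(Y)$, the averages $\frac1N\sum_{n=1}^Nf(T^nx)g(S^ny)$ converge for a.e. $y$.
2. For $g\in L\log^{20}L(X)$ and distinct nonzero integers $k,l$, the averages $\frac1N\sum_{n=1}^Nf(T^{kn}x)g(T^{ln}x)$ converge a.e.

**Theorem B.** Let $\beta\in\mathbb R\setminus\{0,1\}$, $1<p,q\le\infty$ and $1/r=1/p+1/q>0$. Then $B_\beta$ and $M_\beta$ are bounded from $L^p(\mathbb R)\times L^q(\mathbb R)$ to $L^r(\mathbb R)$.

The exponent 20 is not optimized.

**Method.** We regard each input as a bipartite graph. Density increments split a sparse graph, across all scales, into pieces with no large over-dense rectangles. Such a piece has essentially no more 4-cycles than its density predicts. An energy inequality turns this into an almost sharp bound for the singular integral. The argument uses pointwise sparsity, which the usual wave-packet models discard; those models fail below $2/3$ [L].

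The Gaussian matrix-energy method of §2 is adapted from OpenAI's work on the triangular Hilbert transform [O]; see also [KTZ]. We use a different energy, which detects 4-cycles, and prove everything we need. The decomposition in §3 is inspired by [AFKLM] and by the strong regularity lemma.

Besides Bourgain's two theorems for bounded functions, the known range of Theorem B, and interpolation, we use the Fefferman–Stein inequality $\int_{\{M\varphi>\lambda\}}v\lesssim\lambda^{-1}\int|\varphi|Mv$ [FS]. Here $M$ is the uncentred Hardy–Littlewood operator. Integrating in $\lambda$ gives
$$\int M\varphi\cdot v\lesssim\zeta\int v+\log(1/\zeta)\int\varphi\, Mv\qquad(0\le\varphi\le1,\ v\ge0,\ 0<\zeta<\tfrac12).\tag{1.1}$$

**Conventions.** The number $\delta>0$ is sufficiently small, and $L=\log(1/\delta)$. Dyadic cubes of generation $j$ have side $2^{-j}$, where $0\le j\le J$. Constants may depend on $\beta$, on $\varepsilon$ and on a fixed bounded set containing all supports. They never depend on $\delta$, $J$ or the parameter $A\ge1$. Inequalities between self-adjoint operators refer to the usual order.

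## 2. An energy inequality

Let $X_0,X_1,X_2$ be measurable subsets of $\mathbb R$. We also allow $X_i=\mathbb R\times[0,1]$. In that case $x_i$ in an arithmetic expression means the first coordinate, and an interval $I$ means $I\times[0,1]$.

A *triple* consists of real kernels $F_{ik}(x_i,x_k)=F_{ki}(x_k,x_i)$, $i\neq k$, bounded by 1 and with bounded supports. It may depend on $s>0$, being piecewise constant with finitely many jumps. We write $\Delta$ for a jump.

Let $\gamma_s$ be the centred Gaussian density of variance $s$. For $\xi\in\mathbb R^3$ put
$$d\mu_i=\gamma_s(x_i-\xi_i)dx_i,\qquad d\nu_i=\gamma_{2s}(x_i-\xi_i)dx_i,\qquad u_i=(x_i-\xi_i)/\sqrt s,$$
$$\lambda(\xi,s)=\int F_{01}F_{12}F_{20}\,u_0u_1u_2\,d\mu_0d\mu_1d\mu_2 .$$
We may restrict to bounded $X_i$, so that multiplication by $u_i$ is bounded.

Let $\Pi=\{\xi_0+\xi_1+\xi_2=0\}$, with Lebesgue measure in any two coordinates. Put $\psi^\tau=-\gamma_3'''(\cdot-\tau)$, $\psi^\tau_\rho=\rho^{-1}\psi^\tau(\cdot/\rho)$ and $s_0=4^{-J-1}$. Convolving Gaussians gives
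$$\Lambda^\tau:=\int_{s_0}^1\!\int F_{01}F_{12}F_{20}\,\psi^\tau_{\sqrt s}(x_0+x_1+x_2)\,dx\frac{ds}s=\int_{s_0}^1\!\int_\Pi\lambda\big(\xi+(\tau\sqrt s,0,0),s\big)\,d\xi\frac{ds}s.\tag{2.1}$$

For each edge $e=ik$ choose positive *thresholds* $\sigma_e(n)$, $n\ge0$, with $\sigma_e(n+1)/\sigma_e(n)\in[\frac14,\frac12]$. Put
$$\sigma_*(n)=\min_e\sigma_e(n),\qquad L_n=\log(2+1/\sigma_*(n)),\qquad N_e=F_e/\sigma_e(n).$$
Fix $n$ and a vertex $i$. Regard $N_{ik}$ as an operator $L^2(\nu_k)\to L^2(\mu_i)$, and set
$$T^k=N_{ik}N_{ik}^*,\qquad T=\sum_{k\ne i}T^k,\qquad P=T(1+T)^{-1},\qquad D_{i,n}(\xi,s)=\operatorname{tr}(Pu_iPu_i).$$

**Lemma 2.1.** Suppose $\|F_{ik}\|_{L^2(\mu_k)\to L^2(\mu_i)}\le\sigma_{ik}(0)$ for all edges. Let $\xi^{(i)}$ have the same $i$-th coordinate as $\xi$, with $|\xi^{(i)}-\xi|\lesssim\sqrt s$. Then
$$|\lambda(\xi,s)|\lesssim\sum_{n\ge0}L_n\,\sigma_{01}(n)\sigma_{12}(n)\sigma_{20}(n)\sum_iD_{i,n}(\xi^{(i)},s).$$

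*Proof.* Fix $n$ and $i\ne k$. Form $\nu_k$, $T$ and $P=P_i$ at the point $\xi^{(i)}$. Let $N=N_{ik}$ act from $L^2(\mu_k)$ to $L^2(\mu_i)$, with these two measures centred at $\xi$.

Comparing Gaussians gives $\mu_k\lesssim\nu_k$ and $|u_k|1_{|u_k|>R}\,\mu_k\lesssim e^{-R^2/8}\nu_k$. Thus $NN^*\lesssim T$. Operator monotonicity of $t/(1+t)$ then gives $\min(NN^*,1)\lesssim P_i$. Also $T\le(1+2\sigma_*^{-2})P_i$, so for $R=CL_n$,
$$T':=N|u_k|1_{|u_k|>R}N^*\lesssim P_i .$$
For $c\in[\frac14,1]$, let $\mathsf p$ project onto the left singular vectors of $N$ with singular value $>c$. Put $\tilde N=(1-\mathsf p)N$. Then
$$\mathsf p\lesssim P_i,\qquad \tilde N|u_k|\tilde N^*\le R\tilde N\tilde N^*+2T'+2\mathsf pT'\mathsf p\lesssim L_nP_i.\tag{2.2}$$

Now $\lambda=\operatorname{tr}(u_0F_{01}u_1F_{12}u_2F_{20})$. Let $F_e^{(n)}$ be the part of $F_e$ with singular values $\le\sigma_e(n)$. It equals $F_e$ for $n=0$ and tends to 0 in Hilbert–Schmidt norm. Telescoping in $n$ gives three terms for each $n$. In each term one factor is $F_e^{(n)}-F_e^{(n+1)}$, and the others are of the form $F^{(n)}$ or $F^{(n+1)}$.

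Suppose the difference is on the edge $20$, with left and right support projections $\mathsf p_2,\mathsf p_0$. After division by $\prod_e\sigma_e(n)$, the term is at most
$$\big\|\mathsf p_0u_0\tilde N_{01}|u_1|^{1/2}\big\|_{HS}\,\big\||u_1|^{1/2}\tilde N_{12}u_2\mathsf p_2\big\|_{HS}\lesssim L_n(D_{0,n}D_{2,n})^{1/2}$$
by (2.2). The other cases are symmetric. ∎

Put $\Psi(T)=\operatorname{tr}(T-\log(1+T))$, and define
$$\mathcal E=\Psi(T)+\sum_{k\ne i}\Psi(T^k),\qquad \mathcal N=\sum_e\min\big(\|N_e\|_{HS}^2,\|N_eN_e^*\|_{HS}^2\big).$$
The norms in $\mathcal N$ use the measures $\gamma_{4s}(x_k-\xi_k)dx_k$ at all vertices.

**Lemma 2.2.** Let $\chi\ge0$ be bounded and Lipschitz on $\Pi\times(0,\infty)$, with compact support in $s$. Then
$$\iint\chi D_{i,n}\,d\xi\frac{ds}s\lesssim\iint\big(\sqrt s|\nabla_\xi\chi|+s|\partial_s\chi|\big)\mathcal N\,d\xi\frac{ds}s+\sum_{\rm jumps}\int_\Pi\chi|\Delta\mathcal E|\,d\xi .$$

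*Proof.* Take $i=0$ and write $\partial_k=\partial/\partial\xi_k$. After conjugation by square roots of the densities, all operators act on fixed spaces, and $T$ is smooth in trace norm between jumps. With $Q=(1+T)^{-1}$,
$$d\Psi[Y]=\operatorname{tr}(PY),\qquad d^2\Psi[Y,Y']=\operatorname{tr}(QYQY').$$

The operator $T$ is linear in $(\nu_1,\nu_2)$. If $R$ is the row $[N_{01}\ N_{02}]$, then $\Psi(T)=\Psi(R^*R)$, the operator $R^*R$ is linear in $\mu_0$, and $P=R(1+R^*R)^{-1}R^*$. Put
$$\mathcal L=\tfrac12\partial_0^2+\partial_1^2+\partial_2^2,\qquad H_k=\operatorname{tr}(Q\,\partial_kT^k\,Q\,\partial_kT^k).$$
The heat equation for the densities and Cauchy–Schwarz give
$$(\mathcal L-\partial_s)\Psi(T)=\frac{D_{0,n}}{2s}+H_1+H_2,\qquad \partial_1\partial_2\Psi(T)\le\tfrac12(H_1+H_2).$$
Since $(1+T^k)^{-1}\ge Q$, the same computation gives $(\mathcal L-\partial_s)\Psi(T^k)\ge H_k$. Also $\partial_1\partial_2\Psi(T^k)=0$. Hence
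$$\big(\mathcal L-\tfrac52\partial_1\partial_2-\partial_s\big)\mathcal E\ge D_{0,n}/(2s).$$

The symbol of $\mathcal L-\frac52\partial_1\partial_2$ vanishes at $(1,1,1)$. This operator therefore equals $(\partial_1-\partial_0)\mathcal L_1+(\partial_2-\partial_0)\mathcal L_2$, with $\mathcal L_1,\mathcal L_2$ constant-coefficient vector fields. The fields $\partial_k-\partial_0$ are tangent to $\Pi$. Multiply by $\chi$ and integrate by parts once. It remains to prove $\mathcal E+\sqrt s|\nabla\mathcal E|\lesssim\mathcal N$.

Each density, and $\sqrt s$ times its derivative, is $O(\gamma_{4s})$. Let $T^\sharp$ be $T$ formed with $\gamma_{4s}$ in place of $\gamma_{2s}$. For $k=1,2$,
$$\Psi(T)+\sqrt s|\partial_k\Psi(T)|\lesssim\operatorname{tr}\big((T^\sharp)^2(1+T^\sharp)^{-1}\big)\approx\Psi(T^\sharp).$$
For $k=0$ use $R^*R$ instead, and argue likewise for $\Psi(T^k)$. Finally, $\Psi$ increases with each measure, convexity gives $\Psi(Y+Y')\lesssim\Psi(Y)+\Psi(Y')$, and $t-\log(1+t)\approx\min(t,t^2)$. This proves the bound. ∎

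To estimate a jump, differentiate along the segment joining the two triples:
$$|\Delta\mathcal E|\lesssim\sup\sum_{k\ne i}\iint|\Delta N_{ik}|\,|PN_{ik}|\,d\mu_i\,d\nu_k.\tag{2.3}$$
Absolute values refer to kernels. The supremum is over the segment, and over $P$ formed from $T$ or from either $T^k$. In every case $0\le P\le1$, and
$$|P(x,x')|\le2\sigma_*^{-2},\qquad\|P(x,\cdot)\|_{L^2(\mu_i)}\le\sum_{k\neq i}\min\big(\|N_{ik}(x,\cdot)\|_{L^2(\nu_k)},\|T^k(x,\cdot)\|_{L^2(\mu_i)}\big).\tag{2.4}$$
These follow from $P=R(1+R^*R)^{-1}R^*=\sum_kQT^k$ and $\|QN_{ik}\|\le1$.

If $\Delta F_{ik}$ is supported in a family of squares $R'$ of side $\sqrt s$, Cauchy–Schwarz bounds its term in (2.3) by
$$\sigma_{ik}^{-2}\|\Delta F_{ik}\|_{L^2(\mu_i\otimes\nu_k)}\lesssim\sigma_{ik}^{-2}\sum_{R'}\exp\big(-c\operatorname{dist}((\xi_i,\xi_k),R')^2/s\big).\tag{2.5}$$

**Lemma 2.3.** Let $0<\theta<\frac12$, $V\ge1$ and $|\tau|\le2$. Suppose that one kernel $F$ satisfies $\sum\|\Delta F\|_{L^1}\lesssim1$, and that the averages of $|F|$ over intervals of length $\sqrt s$, in either variable with the other fixed, are $O(\theta)$. Suppose that the other two kernels jump only at values $s=4^{-j}$, inside squares of side $2^{-j}$ whose total area over all $j$ is $O(V)$. Then $|\Lambda^\tau|\lesssim\theta^{1/5}V$.

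*Proof.* Use the thresholds $\sigma(n)=C\theta^{1/4}2^{-n}$ for $F$ and $4^{-n}$ for the other kernels. By Schur's test, Lemma 2.1 applies to the integrand in (2.1). We may take each $\xi^{(i)}$ in $\Pi$, equal to $\xi$ plus a vector depending only on $s$.

Extend the triple constantly outside $[s_0,1]$. In Lemma 2.2 take $\chi=\chi(s)$ equal to 1 on $[s_0,1]$, supported in $[s_0/2,2]$, with $s|\chi'|\lesssim1$. We have $\int_\Pi\mathcal N\lesssim16^n$. By (2.5), the jumps of the other two kernels contribute $O(16^nV)$.

By (2.4), $\|P(x,\cdot)\|_2\lesssim4^n$, so $|PF|\lesssim4^n\theta^{1/2}$. The jumps of $F$ therefore contribute $O(\sigma(n)^{-2}4^n\theta^{1/2})=O(16^n)$. Hence
$$|\Lambda^\tau|\lesssim\sum_n(n+\log(1/\theta))\,\theta^{1/4}2^{-n}V\lesssim\theta^{1/5}V.\qquad∎$$

We will verify the hypothesis on averages as follows. Let $H\ge0$ have integral $O(\theta\rho^2)$ on each square of side $\rho\le1$. Fix $(c_1,c_2)$ with $c_1\ne0$. For every $x$ and every interval $I$ of length $\rho$,
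$$\int_I\int_0^1H(x+c_1\omega,y+c_2\omega)\,d\omega\,dy\lesssim\theta\rho,\tag{2.6}$$
because the parallelogram involved is covered by $O(1/\rho)$ such squares.

## 3. Two combinatorial constructions

### Marking

Let $d\in\{1,2\}$ and $0<\theta<1$. Let $D_1,\dots,D_J\subset\mathbb R^d$ satisfy $\sum1_{D_j}\lesssim1$.

Mark all cubes of generation 0. Inductively, mark a cube $R$ of generation $j$ if
$$\Big|R\cap\bigcup_{j'<l\le j}D_l\Big|>\theta|R|,$$
where $j'$ is the generation of its nearest marked strict ancestor.

Call $j$ *marked for a point* if its cube of generation $j$ is marked, and call $J+1$ marked for all points. Let $B_j$ consist of the points lying in some $D_l$ with $j_-<l<j_+$, where $j_-\le j<j_+$ are consecutive marked generations for that point.

**Lemma 3.1.**

1. $\sum_{R'\subset R\text{ marked}}|R'|\lesssim|R|/\theta$ for every dyadic $R$.
2. $|B_j\cap R|\le2^d\theta|R|$ for $R$ of generation $j$.
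3. $\sum_j|1_{B_j}-1_{B_{j-1}}|\lesssim1$. Inside an unmarked cube of generation $j$ we have $D_j\subset B_j=B_{j-1}$.

*Proof.* For successive marked cubes containing a point, the ranges $(j',j]$ are disjoint. Summing the marking inequalities proves (1).

For (2), partition $R$ into its maximal marked strict subcubes and the remaining cubes of generation $J$. In a cube of the first kind, either $B_j$ is empty, or the parent is unmarked and $B_j$ has density at most $2^d\theta$. In a cube of the second kind the density is at most $\theta$.

Part (3) follows from the definition. ∎

### Regular pieces

Fix $\beta\ne1$, a set $U\subset[-1,1]$, and a large square $Q_*$ with integer corners, depending only on $\beta$. Put
$$E=\{(x,z)\in Q_*:(\beta-1)x-z\in U\}.$$
Fix $K\ge2$ and tolerances $\delta\ge\eta_0\ge\eta_1\ge\cdots>0$.

A *piece* $a$ consists of:

- a dyadic square $R_a=I_a\times I_a'$, of generation $j_a$ and side $\ell_a$;
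- a measurable rectangle $S_a\times Z_a\subset R_a$ and a number $\alpha_a$;
- sets $E_{a,j}\subset S_a\times Z_a$ that decrease for $j_a\le j\le J$ and are empty for $j<j_a$.

Start with one piece for each unit dyadic square $R\subset Q_*$. Its rectangle is $R$, its sets are $E\cap R$, and $\alpha=K\delta$.

In *pass* $m\ge1$ we split every piece $a$. Run through $j=j_a,\dots,J$, and let $E'$ be what remains of $E_{a,j}$ after the removals made so far. While some measurable rectangle $S\times Z\subset S_a\times Z_a$, contained in a dyadic square $R$ of generation $j$, satisfies
$$|E'\cap(S\times Z)|>\alpha_a|S||Z|+\eta_m|R|,\tag{3.1}$$
remove $E''=E'\cap(S\times Z)$. Create a new piece with square $R$, rectangle $S\times Z$, number $K\alpha_a$, and sets $E''\cap E_{a,l}$ for $l\ge j$. This loop terminates. The sets left after each step $j$ form the *residual piece*, which keeps the square, rectangle and number of $a$.

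Give each piece a word, appending 1 for a new piece and 0 for a residual piece. At every generation, a piece is partitioned by its offspring. By induction, the sets $E_{a,j_a}$ of the pieces with a given word are disjoint. By (3.1), a word with $k$ ones can occur only if
$$K^k\delta<1.\tag{3.2}$$

Let $\mathcal P$ be the family of pieces with a given word of length $m$ *ending in 0*. The stopping rule gives, for $a\in\mathcal P$ and any rectangle $S\times Z$ in a dyadic square $R$ of generation $j$,
$$|E_{a,j}\cap(S\times Z)|\le\alpha_a|S||Z|+\eta_m|R|.\tag{3.3}$$
The rectangles of these pieces are initial or were created before pass $m$. Thus (3.1) and disjointness give, for every square $R$,
$$\sum_{a\in\mathcal P,\,R_a\subset R}|R_a|\le\frac{|R|}{\eta_{m-1}},\qquad\sum_{a\in\mathcal P}\alpha_a|S_a||Z_a|\lesssim K(|U|+\delta),\qquad|S_a|\ge\eta_{m-1}\ell_a.\tag{3.4}$$

Let $m_a=M1_{S_a}\cdot1_{\{\operatorname{dist}(\cdot,I_a)\le L^2\ell_a\}}$, and define
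$$\varphi_{a,w}(u)=m_a(u)\,1_{Z_a}((\beta-1)u-w),\qquad W_{\mathcal P}(w)=\sum_{a\in\mathcal P}\alpha_a\|\varphi_{a,w}\|_1 .$$
The weak $(1,1)$ inequality gives $\int m_a\lesssim|S_a|\log(1/\eta_{m-1})$. Hence
$$\int W_{\mathcal P}\lesssim K\log(1/\eta_{m-1})\,(|U|+\delta).\tag{3.5}$$

The condition defining $E$ is invariant under translation by $\omega(1,\beta-1)$. So for $0\le\omega\le1$ the translated pieces decompose the same set, on the bounded region that matters below.

## 4. The maximal estimate

Let $\beta\ne1$; the value $\beta=0$ is allowed. Let $I_*=[-\frac1{10},\frac1{10}]$, let $U\subset[-1,1]$, and let $g:\mathbb R^2\to[0,1]$ be measurable and supported in $I_*^2$. On $I_*^2$ define
$$\mathcal A_\rho(x,y)=\frac1\rho\int_{|t|\le\rho}1_U(\beta x+y-t)\,g(x-t,y)\,dt,\qquad\mathcal M=\max_{0\le j\le J}\mathcal A_{2^{-j}}.$$
Note that $\mathcal A_\rho\le2\mathcal M$ for all $\rho\ge2^{-J}$.

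**Proposition 4.1.** For $A\ge1$ there is a set $\Omega$, independent of $g$, with $|\Omega|\le1/A$ and
$$\iint_{\{(x,y)\in I_*^2:\ \beta x+y\notin\Omega\}}\mathcal M\lesssim AL^5(|U|+\delta)(\|g\|_1+\delta).$$

*Proof.* Take $K=2$, $\eta_m=\delta^{20(m+1)}$ and $\theta=\delta^{10}$. By (3.2), the pieces with words $1^{m-1}0$, $m\lesssim L$, partition $E$ at every generation. Let $W$ be the sum of their functions $W_{\mathcal P}$.

By (3.5), the range of $\beta x+y$ contains a compact set $\Gamma$, whose complement $\Omega$ in that range has measure at most $1/A$, such that
$$W\lesssim AL^3(|U|+\delta)\quad\text{on }\Gamma.\tag{4.1}$$
Let $O=\{(x,y)\in I_*^2:\beta x+y\in\Gamma\}$. With $t=x+y+z$, the integrand of $\mathcal A_\rho$ is $F(x,z)G(y,z)$, where $F=1_E$ and $G(y,z)=g(-y-z,y)$.

*Step 1: reduction to marked scales.* Let $j(x,y)$ be the least generation attaining the maximum. For each $y$, apply the marking construction to $D_j=\{x:(x,y)\in O,\ j(x,y)=j\}$. Let $j^+(x,y)$ be the last marked generation not exceeding $j(x,y)$. Put $\rho=2^{-j(x,y)}$ and $\rho_+=2^{-j^+(x,y)}$.

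The even function $\phi=\gamma_3'(\cdot-\sqrt3)-\gamma_3'(\cdot+\sqrt3)$ has a unique, nondegenerate global maximum at 0. Put $\psi=\psi^{\sqrt3}-\psi^{-\sqrt3}=-\phi''$. Then
$$\Phi(t):=\int_1^\infty\Big(1-\frac1r\Big)\psi_r(t)\frac{dr}r=\frac{\phi(0)-\phi(t)}{t^2}\approx\frac1{1+t^2}.$$
Write $\Phi_\rho=\rho^{-1}\Phi(\cdot/\rho)$. Since $\rho_+\int_{\rho_+}^\infty|\psi_r|r^{-2}dr\lesssim\Phi_{\rho_+}$,
$$\Phi_\rho\le\int_\rho^{\rho_+}\Big(1-\frac\rho r\Big)\psi_r\frac{dr}r+C\Phi_{\rho_+}.$$
Integrate against $FG$ in $z$, and call the first resulting term $\mathcal R$. For every $C_1\ge1$ we get
$$c\mathcal M\le\mathcal R+CC_1\mathcal A_{C_1\rho_+}+CC_1^{-1}\mathcal M.\tag{4.2}$$
Fix $C_1$ large enough to absorb the last term.

We claim that $|\iint_O\mathcal R|\lesssim\delta^2$. Since $(1-\rho/r)_+=\int_1^\infty1_{r\ge\kappa\rho}\,\kappa^{-2}d\kappa$, it suffices to bound $\Lambda^{\pm\sqrt3}$ for the triple consisting of $F$, $G$ and
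$$H_s=1_O\,1_{\{\kappa\rho\le\sqrt s\le\rho_+\}},$$
uniformly in $\kappa\ge1$. For $2^{-j-1}<\sqrt s<2^{-j}$, the function $H_s(\cdot,y)$ is supported in the set $B_j$ belonging to $y$. Its averages in $x$ are therefore $O(\theta)$.

Enlarge the $y$-space to $\mathbb R\times[0,1]$, and replace $G$ and $H_s$ by
$$G(y-\beta\omega,z+(\beta-1)\omega),\qquad H_s(x+\omega,y-\beta\omega).$$
The invariance of $F$ shows that $\Lambda^\tau$ is unchanged. By (2.6), the averages of the new $H_s$ in $(y,\omega)$ are also $O(\theta)$. Lemma 2.3 proves the claim.

*Step 2: the marked scales.* Translate the pieces by $\omega(1,\beta-1)$, suppressing $\omega$ from the notation. Fix $y$ and a marked interval $I$ of generation $j$. Let $O_I$ be the set of $x\in I$ with $(x,y)\in O$ and $j^+(x,y)=j$. For fixed $y$ these sets are disjoint.

The integral $\int_{O_I}\mathcal A_{C_12^{-j}}\,dx$ involves $O(1)$ squares of generation $j$. By (3.3) and the layer-cake formula, a piece $a$ with word $1^{m-1}0$ contributes at most a constant times
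$$\alpha_a\int_{O_I\cap S_a}M\big(G(y,\cdot)1_{Z_a}\big)(-x-y)\,dx+\eta_m|I|.$$
It contributes only if $I\subset CI_a$ and $y\in Y_a$, where $Y_a$ is an interval of length $O(\ell_a)$ containing $-I_a-I_a'$. By Lemma 3.1(1) and (3.4), the error terms total $\lesssim\sum_m\eta_m/(\theta\eta_{m-1})\lesssim\delta^2$.

Apply (1.1) with $\zeta=\eta_m$ and the weight $v_{a,y}(x)=1_{S_a}(x)1_\Gamma(\beta x+y)$. This gives
$$\iint_O\mathcal A_{C_1\rho_+}\lesssim\delta^2+L^2\sum_a\alpha_a\int_{Y_a}\int_{Z_a}G(y,z)\,Mv_{a,y}(-y-z)\,dz\,dy.\tag{4.3}$$

Put $x'=-y-z$ and $w'=\beta x'+y=(\beta-1)x'-z$. Let $w^*$ be the leftmost nearest point of $\Gamma$ to $w'$. Define $x^*$ by $(\beta-1)x^*-z=w^*$. These points do not depend on $a$ or $\omega$.

An interval that contains $x'$ and meets $\{v_{a,y}\ne0\}$ has length $\gtrsim|w'-w^*|\approx|x'-x^*|$. Moreover, if $v_{a,y}\not\equiv0$, $y\in Y_a$ and $z\in Z_a$, then $x^*\in CI_a$. Hence $Mv_{a,y}(x')\lesssim m_a(x^*)$.

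The average over $\omega\in[0,1]$ of $\sum_a\alpha_am_a(x^*)1_{Z_a}(z)$ is at most $W(w^*)$. Averaging (4.3) and using (4.1) and (4.2) completes the proof. ∎

Let $I_0=[-c_0,c_0]$, with $c_0=c_0(\beta)$ small, and let $U,U'\subset I_0$. Take $g(u,y)=1_{U'}(\beta u+y)$ on $I_*^2$. For $x\in I_0$ and $w=\beta x+y\in I_0$, the integrand of $\mathcal A_\rho$ is $1_U(w-t)1_{U'}(w-\beta t)$. Chebyshev's inequality and the limit $J\to\infty$ give
$$\big|\{w\in I_0:M_\beta(1_U,1_{U'})>CA^2L^5(|U|+\delta)(|U'|+\delta)\}\big|\le2/A.\tag{4.4}$$

## 5. Two regular kernels on a tree

Use the coordinates $(\xi_0,\xi_1)$ to define dyadic squares $Q\subset\Pi$. For $Q$ of generation $j$ with centre $\xi^Q$, put $\widehat Q=Q\times(4^{-j-1},4^{-j}]$. For $X_i\subset\mathbb R$ put
$$k_j(t)=2^j(1+2^j|t|)^{-10},\qquad\langle X_i\rangle_Q=\int_{X_i}k_j(x-\xi^Q_i)\,dx.$$

A *tree* $\mathcal T$ is a family of dyadic subsquares of a top square $Q_0\in\mathcal T$ that contains all dyadic squares between each of its members and $Q_0$. Let $j_0$ be the generation of $Q_0$.

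Consider a triple on $X_0,X_1,X_2$ indexed by $j_0\le j\le J$. Generation $j$ is used for $4^{-j-1}<s\le4^{-j}$, with constant extension to other $s$. Let $0<\zeta<\frac12$ and $\eta=\zeta^{C_0}$, where $C_0$ is a large absolute constant. Assume that $F_{01}$ does not depend on $j$, and that for $i=0,1$:

- $|F_{i2}|\le1_{E_{i,j}}$ at generation $j$. The sets $E_{i,j}$ decrease and satisfy (3.3), in a translated dyadic grid, with a number $\alpha_i\in[\zeta,1/\zeta]$ and tolerance $\eta$.
- $\sum|\Delta F_{i2}|\lesssim1$ pointwise. The jump from $j-1$ to $j$ is supported in marked squares of generation $j$, and these satisfy Lemma 3.1(1) with some $\theta\ge\zeta$.

**Lemma 5.1.** Suppose $\zeta\le a_i\lesssim1$ and $\langle X_i\rangle_Q\lesssim a_i$ for all $Q\in\mathcal T$ and $i=0,1,2$. Then
$$\sum_{Q\in\mathcal T}\iint_{\widehat Q}|\lambda|\,d\xi\frac{ds}s\lesssim\log^2(1/\zeta)\,\alpha_0\alpha_1a_0a_1a_2|Q_0|.$$

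*Proof. The cutoff.* Let $d(\xi)=\min_{Q\in\mathcal T}(\ell(Q)+\operatorname{dist}(\xi,Q))$, where $\ell(Q)$ is the side length. Let $\chi_0$ be a Lipschitz cutoff equal to 1 on $[0,2]$ and to 0 on $[3,\infty)$. Put
$$\chi=\chi_0(d(\xi)/\sqrt s)\,\chi_0(\sqrt s/\ell(Q_0)).$$
Then $\chi=1$ on every $\widehat Q$, and $\xi\in CQ_0$ on its support. Its derivatives are supported where $\sqrt s\approx d(\xi)$ or $\sqrt s\approx\ell(Q_0)$. Hence
$$\iint\big(\sqrt s|\nabla_\xi\chi|+s|\partial_s\chi|\big)d\xi\frac{ds}s\lesssim|Q_0|.\tag{5.1}$$
On the support, $\xi$ is within $O(\sqrt s)$ of a square of $\mathcal T$ of side $\approx\sqrt s$. So each Gaussian measure on $X_i$ has mass $O(a_i)$.

*Consequences of regularity.* Let $F(x,x')$ be $F_{02}$ or $F_{12}$, in either orientation. Write $\alpha$ for its number, $E$ for its set at a generation $j$ with $4^{-j}\approx s$, and $a,a'$ for the mass bounds at its ends.

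Let $\mu,\nu$ be measures on the two ends with densities $\lesssim$ translates of $k_j$. Apply (3.3) and the layer-cake formula in each square, and sum. For bounded $h,h'\ge0$ this gives
$$\iint1_E\,h(x)h'(x')\,d\mu\,d\nu\le\alpha\int h\,d\mu\int h'\,d\nu+C\eta\|h\|_\infty\|h'\|_\infty.\tag{5.2}$$
Below, $\mathrm{err}$ denotes a quantity $\lesssim\eta\zeta^{-C}$ with $C$ absolute. We choose $C_0$ so large that $\mathrm{err}$ and $\mathrm{err}^{1/2}$ are dominated by all main terms.

Take $\mu,\nu$ Gaussian, and put $\deg x=\int1_E(x,x')d\nu(x')$. By (5.2), $\deg x\lesssim\alpha a'$ outside a set of $\mu$-measure $\mathrm{err}$. Expand $\|FF^*(x,\cdot)\|_2^2$ as a count of 4-cycles through $x$. Apply (5.2) successively to the two edges not containing $x$. We obtain
$$\|FF^*(x,\cdot)\|_2^2\lesssim\alpha^2a(\deg x)^2+\mathrm{err},\qquad\text{and hence}\qquad\|FF^*\|_{HS}^2\lesssim\alpha^4a^2a'^2.\tag{5.3}$$

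Since $\sum|\Delta F|$ is $O(1)$ and supported in the set of generation $j_0$, inequality (5.2) with the weights $k_{j_0}$ gives the first bound below. The second follows from (2.5) and Lemma 3.1(1).
$$\sum_{\rm jumps}\int\chi\|\Delta F\|_{L^1(\mu\otimes\nu)}d\xi\lesssim\alpha aa'|Q_0|,\qquad\sum_{\rm jumps}\int\chi\|\Delta F\|_{L^2(\mu\otimes\nu)}d\xi\lesssim\frac{|Q_0|}\zeta.\tag{5.4}$$

*Thresholds.* Choose $n_0$ with $4^{n_0}\approx\zeta^{-5}$, and set
$$\sigma_{i2}(n)=C\alpha_i\sqrt{a_ia_2}\,2^{-n}\quad(i=0,1),\qquad\sigma_{01}(n)=C\sqrt{a_0a_1}\,2^{-n-\min(n,n_0)}.$$
By (5.3), Lemma 2.1 applies with $\xi^{(i)}=\xi$. It suffices to prove
$$\iint\chi D_{i,n}\,d\xi\frac{ds}s\lesssim4^{n+\min(n,n_0)}|Q_0|,\tag{5.5}$$
because $\sum_n(n+\log(1/\zeta))2^{\min(n,n_0)-n}\lesssim\log^2(1/\zeta)$.

*The case $n>n_0$.* Here $\sigma_{i2}^{-2}\lesssim4^n\zeta^{-4}$, so $\mathcal N\lesssim4^{n+n_0}$. By (2.5) and (5.4), the jumps contribute $O(4^n\zeta^{-5}|Q_0|)$. Lemma 2.2 and (5.1) give (5.5).

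*The case $n\le n_0$.* Use (5.3) for $F_{02},F_{12}$ and the Hilbert–Schmidt norm for $F_{01}$. This gives $\mathcal N\lesssim16^n$.

Consider the jump term of $F(x,x')$, where $x$ is the variable at vertex $i$. Along the segment in (2.3), the kernels are dominated by the sets of the earlier generation, so the preceding bounds apply. By (2.4) and (5.3), $\|P(x,\cdot)\|_2\lesssim4^na^{-1/2}$ outside a set of $x$ of measure $\mathrm{err}$. For such $x$ we have $\|P(x,\cdot)\|_1\lesssim4^n$.

Apply (5.2) with $h=|P(x,\cdot)|$, and with $h'$ the indicator of $\{x':|PF(x,x')|>C'4^n\alpha\}$ for a large $C'$. It shows that this set has measure $\mathrm{err}$. Thus $|PF|\lesssim4^n\alpha$ outside a set of product measure $\mathrm{err}$, while $|PF|\lesssim\zeta^{-C}$ everywhere. The jump term is therefore
$$\lesssim\frac{16^n}{\alpha aa'}\|\Delta F\|_{L^1(\mu\otimes\nu)}+\mathrm{err}^{1/2}\|\Delta F\|_{L^2(\mu\otimes\nu)}.$$
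By (5.4) the jumps total $O(16^n|Q_0|)$. Lemma 2.2 again gives (5.5). ∎

## 6. The local singular integral estimate

Let $\beta\ne0,1$, and put
$$\mathcal B^J(f,g)(w)=\int_{s_0}^1\int f(w-t)g(w-\beta t)\,\psi^0_{\sqrt s}(t)\,dt\frac{ds}s .$$

**Proposition 6.1.** Let $0<\varepsilon<1$, $A\ge1$ and $U,U'\subset[-1,1]$. For real $f,g$ with $|f|\le1_U$ and $|g|\le1_{U'}$,
$$\big|\{w\in[-1,1]:|\mathcal B^J(f,g)|>CA^3\delta^{-3\varepsilon}(|U|+\delta)(|U'|+\delta)\}\big|\le2/A.$$

*Proof.* Set
$$K=\delta^{-\varepsilon},\qquad\eta_0=\delta^{60},\qquad\zeta_m=\eta_{m-1}^3,\qquad\eta_m=\zeta_m^{C_0}.$$
Perform $2\lceil1/\varepsilon\rceil+1$ passes on $E$. There are $O(1)$ words, and $\log(1/\eta_m)\lesssim L$.

Do the same for $\{(y,z)\in Q_*:(1-\beta)y-\beta z\in U'\}$, whose invariant direction is $(-\beta,\beta-1)$. For its pieces $b$ and families $\mathcal P'$ use
$$\varphi'_{b,w}(u)=m_b(w-\beta u)1_{Z_b}((\beta-1)u-w),\qquad W'_{\mathcal P'}(w)=\sum_{b\in\mathcal P'}\alpha_b\|\varphi'_{b,w}\|_1 .$$
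The analogue of (3.5) holds. Choose a compact $\Gamma\subset[-1,1]$, with complement of measure at most $1/A$, on which all these functions satisfy
$$W_{\mathcal P}\lesssim AKL(|U|+\delta),\qquad W'_{\mathcal P'}\lesssim AKL(|U'|+\delta).\tag{6.1}$$

For real $h$ with $|h|\le1_\Gamma$, define
$$F(x,z)=f((\beta-1)x-z),\quad G(y,z)=g((1-\beta)y-\beta z),\quad H(x,y)=h(\beta x+y)1_{[0,1]}(x).$$
Only a bounded part of $F$ and $G$ matters, so we may truncate them to $Q_*$ or its translates. Then $\Lambda^0(F,G,H)=\int h\,\mathcal B^J(f,g)$. By Chebyshev's inequality it suffices to prove
$$|\Lambda^0(F,G,H)|\lesssim A^2K^2L^C(|U|+\delta)(|U'|+\delta).\tag{6.2}$$

*Step 1: confining the jumps to marked squares.* Let $D_j$ be the set of points whose membership in some piece of $E$ changes from generation $j-1$ to $j$. A point changes at most twice for each word, so $\sum1_{D_j}\lesssim1$. Apply the marking construction with $\theta=\delta^{10}$, obtaining sets $B_j$. Do the same for the second decomposition with $\theta'=\delta^{60}$, obtaining $B_j'$.

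Translate the first construction by $\omega(1,\beta-1)$ and the second by $\omega'(-\beta,\beta-1)$. Here $\omega,\omega'$ are independent and uniform in $[0,1]$. At generation $j$, let $F^\omega$ be $F$ with the translated $B_j$ deleted. Define $G^{\omega'}$ likewise. Then
$$\Lambda^0(F,G,H)=\Lambda^0(F-\mathbb EF^\omega,G,H)+\mathbb E\Lambda^0(F^\omega,G-\mathbb EG^{\omega'},H)+\mathbb E\Lambda^0(F^\omega,G^{\omega'},H).$$

Both components of each translation vector are nonzero. By Lemma 3.1 and (2.6), Lemma 2.3 applies to the first two terms. They are $O(\theta^{1/5})$ and $O(\theta'^{1/5}/\theta)$ respectively, hence $O(\delta^2)$.

*Step 2: pairs of regular pieces.* At a given generation, a point $(x,z)$ of the first set and a point $(y,z)$ of the second each determine a word. By (3.2) both words have fewer than $1/\varepsilon$ ones. So they have a first common zero, at some position $m$.

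Sorting by the words up to that position splits $F^\omega G^{\omega'}$ into $O(1)$ sums
$$\sum_{a\in\mathcal P}\sum_{b\in\mathcal P'}F_aG_b.$$
Here $\mathcal P,\mathcal P'$ have words of the same length $m$ ending in 0. The kernel $F_a$ is the restriction of $F^\omega$ to the translated piece $a$, and similarly for $G_b$. By Lemma 3.1(3), these kernels have bounded pointwise variation and jump only in marked squares.

Fix one such sum and put $\zeta=\zeta_m$. Let $\lambda_{ab}$ be the form $\lambda$ of $(F_a,G_b,H)$. It is unchanged if we restrict the variables to
$$X_0=S_a+\omega,\qquad X_1=S_b-\beta\omega',\qquad X_2=(Z_a+(\beta-1)\omega)\cap(Z_b+(\beta-1)\omega').$$

Let $\tilde\Gamma=\{(x,y):0\le x\le1,\ \beta x+y\in\Gamma\}$. Call a dyadic square $Q\subset\Pi$ of generation $j\ge\max(j_a,j_b)$ *admissible* if it contains a point $\xi$ for which
$$\operatorname{dist}((\xi_0,\xi_2),R_a),\qquad\operatorname{dist}((\xi_1,\xi_2),R_b),\qquad\operatorname{dist}((\xi_0,\xi_1),\tilde\Gamma)$$
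are all at most $L2^{-j}$. Here $R_a,R_b$ are the translated squares.

If $d$ is the distance to a planar set of diameter $O(\ell)$, then
$$\iint_{s\le\ell^2,\ d>L\sqrt s}e^{-d^2/4s}\,d\xi\frac{ds}s\lesssim e^{-L^2/8}\ell^2 .$$
For the three distances above, $Ce^{-d^2/4s}$ bounds $\sum_b|\lambda_{ab}|$, $\sum_a|\lambda_{ab}|$ and $\sum_{a,b}|\lambda_{ab}|$ respectively. By (3.4), all inadmissible squares together contribute $O(e^{-L^2/8}/\eta_{m-1})=O(\delta^2)$.

Let $\Pi_{ab}$ be the union of the admissible squares. If $\ell_b\le\ell_a$ and $\Pi_{ab}\neq\emptyset$, then $|\Pi_{ab}|\lesssim L^2|R_b|$, and $R_b$ lies in a square of side $CL\ell_a$ determined by $a$. By (3.4) and symmetry,
$$\sum_{a,b}|\Pi_{ab}|\lesssim L^4\eta_{m-1}^{-2}.\tag{6.3}$$

*Step 3: trees.* Take the admissible squares of generation $\max(j_a,j_b)$ as tops. Given a top $Q_0$, take as further tops the maximal admissible $Q\subset Q_0$ with $\langle X_i\rangle_Q>C_2\langle X_i\rangle_{Q_0}$ for some $i$.

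For $\xi\in Q\subset Q_0$ we have $\langle X_i\rangle_Q\lesssim\langle X_i\rangle_{Q_0}+M1_{X_i\cap I}(\xi_i)$, where $I$ is an interval of length $C\ell(Q_0)$ about $\xi_i^{Q_0}$. By the weak $(1,1)$ inequality, the new tops cover at most half of $Q_0$ if $C_2$ is large.

The admissible squares thus split into trees whose tops contain disjoint subsets of at least half their measure. Apply Lemma 5.1 to each tree, with $a_i=\langle X_i\rangle_{Q_0}+\zeta$:
$$\sum_{Q\text{ admissible}}\iint_{\widehat Q}|\lambda_{ab}|\,d\xi\frac{ds}s\lesssim L^2\alpha_a\alpha_b\int_{\Pi_{ab}}\Big(\zeta+\sup_{Q\ni\xi\text{ admissible}}\prod_i\langle X_i\rangle_Q\Big)d\xi.\tag{6.4}$$

*Step 4: summing over pieces.* Write $\xi=(u,w-\beta u,(\beta-1)u-w)$, so that $d\xi=du\,dw$. Let $w^*$ be the leftmost nearest point of $\Gamma$ to $w$.

If $\xi$ lies in an admissible $Q$ of generation $j$, then $|w|\lesssim L$ and $|w-w^*|\lesssim L2^{-j}$. Replacing $w$ by $w^*$ changes each $k_j$-average by a factor of at most $CL^{10}$.

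For any set $S$ and all $x,t$,
$$(k_j*1_S)(x)\lesssim(1+2^j|t|)\,M1_S(x+t).$$
Use this to move the factors for $X_0$ and $X_1$ inside the integral defining the factor for $X_2$. The remaining kernel is $O(2^j(1+2^j|t|)^{-8})$, so
$$\prod_i\langle X_i\rangle_Q\lesssim L^{30}M\big(\varphi_{a,w^*}(\cdot-\omega)\,\varphi'_{b,w^*}(\cdot-\omega')\big)(u).$$
The cutoffs in $m_a,m_b$ lose nothing here. Indeed, admissibility and the factors $1_{Z_a},1_{Z_b}$ force their arguments to lie within $O(L\ell_a)$ of $I_a$ and $O(L\ell_b)$ of $I_b$.

Apply (1.1) in $u$, with $v$ the indicator of a section of $\Pi_{ab}$. Next observe that
$$\mathbb E\int\varphi_{a,w^*}(u-\omega)\varphi'_{b,w^*}(u-\omega')\,du\le\|\varphi_{a,w^*}\|_1\|\varphi'_{b,w^*}\|_1 .$$
By (6.3), the expectation of the sum of (6.4) over $a,b$ is at most a constant times
$$L^C\Big(K^2\zeta\eta_{m-1}^{-2}+\int_{|w|\lesssim L}W_{\mathcal P}(w^*)W'_{\mathcal P'}(w^*)\,dw\Big).$$
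Since $\zeta\eta_{m-1}^{-2}\le\delta^{60}$, the bounds (6.1) give (6.2). ∎

## 7. Proof of Theorem B

Let $1<p,q<2$.

*A local bound in measure.* Let $\mathcal S$ be $M_\beta$ or $\mathcal B^J$. We claim that for every $\kappa>0$ there is $C_\kappa$ such that, for $f,g$ supported in $I_0$,
$$|\{w\in I_0:|\mathcal S(f,g)|>C_\kappa\|f\|_p\|g\|_q\}|\le\kappa.\tag{7.1}$$

We may take $f,g$ real and of norm 1. Write $f=\sum_{m\ge0}2^mf_m$ with $|f_m|\le1_{U_m}$ and $|U_m|\lesssim2^{-mp}$. Decompose $g$ likewise. Apply (4.4) or Proposition 6.1 to $(f_m,g_n)$, with $\delta=\delta_04^{-m-n}$ for a fixed small $\delta_0$, and with $A=A_0(1+m+n)^3$.

The exceptional sets have total measure $O(1/A_0)$. Outside them,
$$|\mathcal S(f,g)|\lesssim A_0^3\sum_{m,n}(1+m+n)^92^{6\varepsilon(m+n)}2^{-(p-1)m-(q-1)n}.$$
The sum converges for small $\varepsilon$, which proves (7.1).

We have $\int_0^\infty\psi^0_{\sqrt s}(t)\,ds/s=2\gamma_3''(0)/t$. The truncated kernels are odd and $O(1/|t|)$. The part $s>1$ is a bounded kernel, whose operator maps $L^1\times L^1$ to $L^1$. Letting $J\to\infty$ therefore gives (7.1) for $B_\beta$ on $C_c^\infty$ functions.

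*Weak type.* We use Stein's random translation argument [S]. Let $f,g\in C_c^\infty$, and let $O\subset\{|B_\beta(f,g)|>\lambda\}$ be bounded and of positive measure. By dilation, assume that $O$ and both supports lie in $\frac12I_0$.

Put $n=\lceil1/|O|\rceil$. Choose independent uniform points $t_1,\dots,t_n\in\frac12I_0$ and independent random signs $\epsilon_i,\epsilon_i'$. Set
$$\tilde f=\sum_i\epsilon_if(\cdot-t_i),\qquad\tilde g=\sum_i\epsilon_i'g(\cdot-t_i).$$
Since $p,q\le2$, we have $\mathbb E\|\tilde f\|_p^p\le n\|f\|_p^p$ and $\mathbb E\|\tilde g\|_q^q\le n\|g\|_q^q$.

The set $\bigcup_i(O+t_i)\subset I_0$ has expected measure $\gtrsim1$. At each of its points, $|B_\beta(\tilde f,\tilde g)|>\lambda$ with probability at least $1/4$ in the signs. This is because a random signed sum is at least as large as any prescribed term with probability at least $1/2$, a fact we apply twice.

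By Markov's inequality, some outcome has $|\{w\in I_0:|B_\beta(\tilde f,\tilde g)|>\lambda\}|\gtrsim1$ together with $\|\tilde f\|_p\|\tilde g\|_q\lesssim n^{1/r}\|f\|_p\|g\|_q$. Then (7.1) gives
$$\lambda|O|^{1/r}\lesssim\|f\|_p\|g\|_q.$$
For $M_\beta$ use $\tilde f=\max_i|f(\cdot-t_i)|$ and $\tilde g=\max_i|g(\cdot-t_i)|$ instead.

Both operators thus map $L^p\times L^q$ to $L^{r,\infty}$ for all $1<p,q<2$. The multilinear Marcinkiewicz theorem [GLLZ] applies to operators sublinear in each input. It turns weak-type bounds at three non-collinear points $(1/p,1/q)$, with $1/r=1/p+1/q$, into strong bounds inside their triangle. This proves Theorem B for $1<p,q<2$.

In every remaining case $r>2/3$. These cases are covered by [LT] and [L], and by Hölder's inequality for $M_\beta$ when $r>1$. ∎

## 8. Proof of Theorem A

Let $0<a,b\le1$ and $\delta=\delta_0ab$, with $\delta_0$ small and fixed. Let $U\subset X$ satisfy $\mu(U)\le a$.

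*Transference for return times.* Define
$$\Theta_N(x)=\sup\int_Y\max_{N'\le N}\frac1{N'}\sum_{n=1}^{N'}1_U(T^nx)g(S^ny)\,d\nu(y).$$
The supremum is over all systems $Y$ and all $0\le g\le1$ with $\int g\le b$. It depends only on a finite word of $x$, so it is measurable. We claim that $\Theta=\sup_N\Theta_N\le1$ satisfies
$$\mu\{\Theta>CA^3L^5ab\}\lesssim1/A.\tag{8.1}$$

Fix $N$ and $x$. Put $h=1/(30N)$, and call $[nh,(n+1)h)$ cell $n$. Let $\tilde U$ be the union of the cells $0\le n<2N$ with $T^nx\in U$. Outside a set of $x$ of measure $1/A$, we have $|\tilde U|\le Aa$.

For $0\le i<N$ choose $(Y_i,S_i,g_i)$ attaining at least half of $\Theta_N(T^ix)$, and a random point $y_i\in Y_i$. Define $g(u,w)=g_i(S_i^ky_i)$ for $u$ in cell $k$, $0\le k<2N$, and $w$ in cell $i$. Then $\mathbb E\|g\|_1\le b$.

Take $\beta=0$ and $2^{-J}\le h$ in §4, with the set $\tilde U$. Restricting $u$ and $-t$ to left halves of cells shows that
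$$\mathbb E\int_{I_*}\mathcal M(u,w)\,du\gtrsim\Theta_N(T^ix)\qquad\text{for $w$ in the left half of cell $i$.}$$
The set $\Omega$ in Proposition 4.1 does not depend on $g$, so we may take expectations there. By Chebyshev's inequality, $\Theta_N(T^ix)\lesssim A^3L^5ab$ for all but $O(N/A)$ indices $i$. Integrating in $x$ and letting $N\to\infty$ proves (8.1).

*Transference for double recurrence.* Let also $\mu(U')\le b$. Take $\beta=l/k$ and $h=c/N$ with $c$ small. Form $\tilde U,\tilde U'\subset I_0$ in the same way, using the cells $|n|\le(1+|k|+|l|)N$.

Suppose $w$ is in the middle third of cell $i$ and $|t+knh|<h/(3+3|\beta|)$. Then $w-t$ lies in cell $i+kn$ and $w-\beta t$ lies in cell $i+ln$. Outside a set of $x$ of measure $2/A$, we have $|\tilde U|\le Aa$ and $|\tilde U'|\le Ab$. So (4.4) gives, as before,
$$\mu\Big\{\sup_N\frac1N\sum_{n=1}^N1_U(T^{kn}x)1_{U'}(T^{ln}x)>CA^4L^5ab\Big\}\lesssim1/A.\tag{8.2}$$

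*Conclusion.* Put $a_m=2^{-m}(1+m)^{-20}$. Let $U_0=X$, and let $U_m=\{|f|>2^{m-1}\}$ for $m\ge1$. Define $U_n'$ from $g$ in the same way. Multiplying $f$ and $g$ by small constants, we may assume that these sets have measures at most $a_m$ and $a_n$.

Let $\Theta_{m,n}\le1$ be the function in (8.1), or the supremum in (8.2), for $U_m$, $U_n'$, $a=a_m$ and $b=a_n$. Apply these bounds with $A=(1+m+n)^3$. By Borel–Cantelli, for a.e. $x$,
$$\Theta_{m,n}(x)\lesssim(1+m+n)^{17}a_ma_n$$
for all but finitely many $(m,n)$. Hence
$$\sum_{m,n}2^{m+n}\Theta_{m,n}(x)<\infty.\tag{8.3}$$
In the return times case, this set of $x$ does not depend on $Y$ or $g$.

Let $f^{(j)}=f1_{|f|\le2^j}$ and $g^{(j)}=g1_{|g|\le2^j}$. Then
$$|f\otimes g-f^{(j)}\otimes g^{(j)}|\le\sum_{\max(m,n)>j}2^{m+n}1_{U_m}\otimes1_{U_n'}.$$
By (8.3), the supremum over $N$ of the averages of this difference tends to 0 as $j\to\infty$. In part 1 this holds in $L^1(\nu)$, for every $Y$ and $g$. In part 2 it holds for a.e. $x$.

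The averages for the bounded pairs $(f^{(j)},g^{(j)})$ converge by [B1] and [B2]. In part 1, let $X_f$ be the intersection of the set where (8.3) holds with Bourgain's universal sets for the countably many $f^{(j)}$. Both assertions follow. ∎
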